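# Rigidity for algebraic cobordism and local vanishing in motivic cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that algebraic cobordism with finite invertible coefficients satisfies Gabber rigidity in bidegrees $(i,j)$ with $j\ge1$ and $i\le 2j$. No regularity is assumed: the theorem applies to every henselian local ring and to every henselian pair over a field.

The local vanishing conjecture of Elmanto and Morrow predicts similar behaviour for motivic cohomology. We show that it fails in every bidegree in which it was open. Away from the characteristic, we deduce from rigidity that it holds up to an error logarithmic in the dimension. In particular, the motivic cohomology of a Noetherian $\mathbb Q$-scheme of dimension $d$ is computed Nisnevich locally by algebraic cycles in all positive weights $j\ge d-1$.

## 1. Introduction

Let $(A,I)$ be a henselian pair and $\ell$ a prime invertible in $A$. By the rigidity theorem of Suslin, Gillet–Thomason and Gabber [Su, GT, Ga], the map $K_n(A;\mathbb Z/\ell)\to K_n(A/I;\mathbb Z/\ell)$ is an isomorphism for $n\ge1$, however singular $A$ may be. For other cohomology theories of motivic homotopy theory, rigidity was established for henselisations of smooth varieties [PY, HY, AD, Dr].

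The singular case is a different problem. Connective $K$-theory is left Kan extended from smooth algebras. The value of a motivic spectrum on a singular ring is instead dictated by cdh descent, so it involves the global geometry of blow-ups, and its classes need not come from smooth algebras. We prove that Voevodsky's algebraic cobordism is nevertheless rigid, in the range corresponding to non-negative $K$-groups.

**Theorem 1.1** (Rigidity). *Let $(A,I)$ be a henselian pair, $\ell$ a prime, and $j\ge1$.*

1. *Suppose that $A$ is an algebra over a henselian local ring (for example a field) in which $\ell$ is invertible. Then*
$$\mathrm{MGL}^{i,j}(A;\mathbb Z/\ell)\longrightarrow \mathrm{MGL}^{i,j}(A/I;\mathbb Z/\ell)$$
*is bijective for $i<2j$ and injective for $i=2j$.*
2. *The same holds for the motivic sphere spectrum, provided that $\ell$ is odd and $A$ contains a field in which $\ell\neq0$ and $-1$ is a sum of squares.*

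Part (1) includes henselian local rings of mixed characteristic. Its proof does not use resolution of singularities.

### 1.1 The local vanishing conjecture

Elmanto and Morrow [EM] construct motivic complexes $\mathbb Z(j)^{\rm mot}$ for equicharacteristic schemes, and ask how much of this theory is determined by smooth algebras. For a local ring $A$ they identify $\tau^{\le j}\mathbb Z(j)^{\rm mot}(A)$ with the left Kan extension $\mathbb Z(j)^{\rm lse}(A)$ of Bloch's cycle complex. They propose the following answer [EM, Conjecture 7.13].

**Conjecture.** *If $A$ is a local ring containing a field, then $H^i_{\rm mot}(A,\mathbb Z(j))=0$ for $j<i\le 2j$, and also for $i=2j+1$ when $A$ is henselian.*

They prove this rationally, for $i=j+1$, and for $i=j+2$ when $A$ is henselian. All the remaining integral cases are false.

**Theorem 1.2** (see §7.2). *Let $k$ be an algebraically closed field, $\ell$ a prime invertible in $k$, and $j\ge2$.*

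1. *For each $j+2\le i\le 2j$ there is a local ring $A$, essentially of finite type over $k$, such that $H^i_{\rm mot}(A,\mathbb Z(j))$ has an element of order $\ell$.*
2. *For each $j+3\le i\le 2j+1$ the same holds with $A$ the henselisation of such a ring.*

The failure is nonetheless small. Put $w_m=\sum_{a=1}^m(\ell^a-1)$. Let $\lambda_\ell(n)$ be the largest $m\ge0$ with $w_m\le n$, and set $\lambda_\ell(n)=0$ for $n<0$. Thus $\lambda_\ell(n)\le\log_\ell(n+1)$ for $n\ge0$.

**Theorem 1.3** (Local vanishing; see §7.1). *Let $A$ be a local ring containing a field, of valuative dimension $\le d$. Let $\ell$ be a prime invertible in $A$, and $j\ge1$. Then*
$$H^i_{\rm mot}(A,\mathbb Z(j))_{(\ell)}=0\qquad\text{for } j<i\le 2j-\lambda_\ell(d-j).$$
*If $A$ is henselian, this holds for $j<i\le 2j+1-\lambda_\ell(d-j-1)$.*

For Noetherian rings the valuative dimension is the Krull dimension. So the conjecture holds for a Noetherian henselian local $\mathbb Q$-algebra of dimension $d\geq j$ after inverting $(d-j)!$. The examples of Theorem 1.2 attain both bounds when $\ell$ is large (Remark 7.1).

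### 1.2 Relation to algebraic cycles

**Corollary 1.4.** *Let $X$ be a Noetherian $\mathbb Q$-scheme of dimension $\le d$, and let $j\ge\max(1,d-1)$. Then*
$$(L_{\rm Nis}\mathbb Z(j)^{\rm lse})(X)\xrightarrow{\ \sim\ }\mathbb Z(j)^{\rm mot}(X).$$
*The same holds for $\mathbb F_p$-schemes after inverting $p$.*

The left side is built from complexes of algebraic cycles [EM, Remark 3.4]. The case $d\le2$ is proved in [EM, §9].

### 1.3 The proof of rigidity

The main task is to show that $\mathrm{MGL}^{2j,j}(B;\mathbb Z/\ell)$ vanishes for a henselian local ring $B$. Let $Q=(\mathbb P^1\times\mathbb P^1)\smallsetminus\Delta$. We first show that every class in $\mathrm{MGL}^{2j,j}(S)$, for an affine scheme $S$, is an integral over $Q^n$ of a quasi-smooth subscheme of $S\times Q^n$. We then prove a moving lemma for projective quasi-smooth schemes.

If $Q$ were projective, these two results would give integral vanishing. One cannot expect this: already $KH_0(B)$ need not be $\mathbb Z$. The obstruction coming from the boundary of $Q$ lies in the difference between $K$ and $KH$, which is uniquely $\ell$-divisible. To exploit this, we regard mod-$\ell$ classes as integral classes on an affine surface $\Pi$. We construct an invertible correspondence on $\Pi$ which factors through a torsion line bundle on a relative curve, and this torsion removes the obstruction.

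We do not treat cobordism in weights $j\le0$, or $p$-torsion in characteristic $p$.

### 1.4 Related work

Quasi-smooth schemes were introduced into cobordism by Lowrey–Schürg [LS] and Annala [An]. Finite ones model $\mathrm{MGL}$ locally on smooth varieties [EHKSY]. The induction by blow-ups in §4 is used by Chen–Ding [CD, Theorem 3.1] for classical lci schemes over a regular local ring; we need a derived version over a singular affine base.

Section 3 combines Quillen's patching device [Qu] with the descent criterion of Asok–Hoyois–Wendt [AHW]. Annala–Shin [AS] used Milnor operations and singular models of suspensions to find motivic classes which do not lift to cobordism. Our counterexamples start from the same idea and pass to local rings by Milnor excision.

### 1.5 Outline of the paper

Section 2 fixes notation. Sections 3, 4 and 5 contain the three steps described in §1.3. Theorem 1.1 is proved in §6, and the results on motivic cohomology in §7.

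## 2. Notation and recollections

### 2.1 Cohomology theories

Let $E$ be a motivic spectrum over $\mathbb Z$ or over a field. For a qcqs scheme $X$ over that base, put $E(X)=\mathrm{map}_{\mathrm{SH}(X)}(1,E_X)$ and $E^{i,j}(X)=\pi_0(\Sigma^{i,j}E)(X)$. Coefficients in $\mathbb Z/\ell$ refer to $E/\ell$. For $Y\subseteq X$ closed, $E(X,Y)$ is the fibre of $E(X)\to E(Y)$. For a ring and an ideal we write $E(A,I)$.

The presheaf $E$ is a finitary, $\mathbb A^1$-invariant cdh sheaf [Ci]. It satisfies Milnor excision [EHIK2]: a ring map carrying $I$ isomorphically onto an ideal does not change $E(A,I)$.

Connectivity of motivic spectra over a field $k$ refers to Morel's homotopy $t$-structure. The spectrum $\Sigma^{2q,q}\mathrm{MGL}$ is $q$-connective and $\mathrm{MGL}^{0,0}(k)=\mathbb Z$ [Ho, §3]. On smooth $k$-schemes $\mathrm{MGL}^{i,j}$ vanishes for $i>2j$.

We write $\Omega^j=\mathrm{MGL}^{2j,j}$ and $\Lambda=\bigoplus_{j\le0}\Omega^j(\mathbb Z)$. In the rest of this section and in §§3–5, schemes are Noetherian of finite dimension.

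### 2.2 Cycles

A *cycle of codimension $c$* over an affine scheme $S$ is a projective quasi-smooth morphism of derived schemes $\pi:V\to S$ of virtual dimension $-c$. The cohomology of $V$ is that of its classical truncation.

By [Kh] there are $\mathrm{MGL}$-linear Gysin maps $\pi_*\mathrm{MGL}_V\to\Sigma^{2c,c}\mathrm{MGL}_S$ for proper quasi-smooth morphisms. They are compatible with composition and derived base change, and they extend the usual Gysin maps between smooth schemes. We denote the map on cohomology by $\int_V$ and put $[V]=\int_V1$. A class in $\Omega^j(S)$ is *geometric* if it is a $\Lambda$-linear combination of classes $[V]$. The cycles involved may be taken of codimension $\ge j$.

Chern classes are nilpotent, and the formal group law has coefficients in $\Lambda$. The derived zero locus of a section of a line bundle $L$ has class $c_1(L)$. If $F$ has rank $e+1$ and $\pi$ is the projection of $\mathbb P(F)$, then
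$$\pi_*\big(c_1(\mathcal O(1))^e\big)=1+\epsilon,\tag{2.1}$$
where $\epsilon$ is a polynomial over $\Lambda$, without constant term, in the Chern classes of $F$. This is checked in the universal case over $B\mathrm{GL}_{e+1}$.

### 2.3 Compact supports

For $U\to S$ smooth of relative dimension $n$, put $h(U)=\mathrm{MGL}\otimes\Sigma^\infty U_+\in \mathrm{SH}(S)$. If $\bar U$ is a compactification over $S$ with boundary $Y$, purity and localisation give
$$[\Sigma^{a,b}1,h(U)]=\mathrm{MGL}^{2n-a,n-b}(\bar U,Y).\tag{2.2}$$
The pairing of such a class $\kappa$ with a class $\alpha$ on $U$ is written $\int_U\alpha\kappa$. An element of the relative Picard group $\mathrm{Pic}(\bar U,Y)$ has a first Chern class in $\Omega^1(\bar U,Y)$.

### 2.4 The affine quadric

Let $Q=\{uv=s(1-s)\}\subset\mathbb A^3_{\mathbb Z}$. The divisor $u=0$ consists of two disjoint lines $L_0$ and $L_1$, on which $s=0$ and $s=1$. The opens $U_0=Q\smallsetminus L_1$ and $U_1=Q\smallsetminus L_0$ are affine planes, with coordinates $(u,s/u)$ and $(u,(1-s)/u)$. Their intersection is $U_{01}=\operatorname{Spec}\mathbb Z[u^{\pm1},s]$. Thus $Q\simeq Q/U_0\simeq S^{2,1}$, and $[L_1]$ is the standard generator of its reduced cohomology.

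We identify $Q$ with $(\mathbb P^1\times\mathbb P^1)\smallsetminus\Delta$, so that $L_1$ lies in a ruling. Let $\Phi$ be $\mathcal O(1,-1)$ with its trivialisation along $\Delta$. Define
$$\operatorname{tr}(\alpha)=\int_Q\alpha\,c_1(\Phi),$$
ordering the factors so that $\operatorname{tr}[L_1]=1$.

Finally, $p_N\in\mathbb Z[s]$ denotes a polynomial congruent to $0$ modulo $s^N$ and to $1$ modulo $(1-s)^N$. Then $u^N$ divides $p_N$ on $U_0$, and it divides $1-p_N$ on $U_1$.

## 3. Cobordism classes and polynomial maps

The goal of this section is the following description of cobordism on a possibly singular affine scheme.

**Theorem 3.1.** *Let $S$ be affine and $\alpha\in\Omega^j(S)$. There are $n\ge0$ and a quasi-smooth closed immersion $V\to S\times Q^n$ of virtual codimension $j+n$ such that $\alpha=\pm\operatorname{tr}^n[V]$.*

### 3.1 Complements of subvarieties of affine space

Let $Z\subset\mathbb A^M_{\mathbb Z}$ be a smooth closed subscheme of codimension $m$, with ideal $I_Z$ and complement $X$. Fix $x_0\in X(\mathbb Z)$. There is a unique class $\theta\in\mathrm{MGL}^{2m-1,m}(X)$ which vanishes at $x_0$ and whose boundary is the Thom class of $Z$.

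Put $X_1=\mathbb A^{M+1}\smallsetminus(Z\times0)$, with base point $(x_0,1)$. Let $\theta_1$ be the pushforward of $\theta$ along the divisor $X\times0\subset X_1$. It vanishes at the base point, and its boundary is the Thom class of $Z\times0$ up to sign. Define
$$\sigma:X\times Q\to X_1,\qquad \sigma(x)=(sx+(1-s)x_0,\ u).$$
This map is transverse to $X\times 0$. Since $\theta$ vanishes at $x_0$, we get
$$\sigma^*\theta_1=\theta\cdot[L_1].\tag{3.1}$$
Iterating the construction defines $(X_r,\theta_r)$ for all $r\ge0$.

**Lemma 3.2.** *Let $R\to R/J$ be a surjection of rings and $x\in X(R)$. Let $g\in X((R/J)[\lambda])$ satisfy $g(0)\equiv x$. Then $\sigma(g)$ lifts to a point of $X_1(R[\lambda]\otimes\mathcal O(Q))$.*

*Proof.* Over any ring $R'$, the following automorphisms of $\mathbb A^{M}\times\mathbb A^1$ preserve $X_1$:
$$(\xi,\phi)\mapsto(\xi+\phi w,\phi)\quad(w\in R'^M),\qquad(\xi,\phi)\mapsto(\xi,\phi+f(\xi))\quad(f\in I_Z\otimes R').$$
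They lift along surjections of rings.

For $y\in X(R')$ there is $f\in I_Z\otimes R'$ with $f(y)=1$. Hence over $U_1$ these automorphisms carry $\sigma(y)$ successively to $(y,u)$, $(y,1)$ and $(0,1)$. Over $U_0$ they carry it to $(x_0,u)$, $(x_0,1)$ and $(0,1)$.

Applying this to $x$ and $g$, we find automorphisms $\epsilon_i(\lambda)$ of $(\mathbb A^{M+1},X_1)$ over $R[\lambda]\otimes\mathcal O(U_i)$ such that $\epsilon_i(\lambda)\sigma(x)\equiv\sigma(g)$ modulo $J$. Replacing $\epsilon_i(\lambda)$ by $\epsilon_i(\lambda)\epsilon_i(0)^{-1}$, we may assume $\epsilon_i(0)=1$. Over $U_{01}$, the automorphism $\tau(\lambda)=\epsilon_0(\lambda)^{-1}\epsilon_1(\lambda)$ then fixes $\sigma(x)$ modulo $J$ and satisfies $\tau(0)=1$.

Following Quillen, take $p=p_N$ with $N$ large. The coefficients of $\tau$ have poles of bounded order along $u=0$. So $\tau(p\lambda)$ extends over $U_0$ and is the identity modulo $u$. Likewise $\tau(\lambda)^{-1}\tau(\lambda+\mu)$ is the identity at $\mu=0$. Substituting $\mu=(p-1)\lambda$ shows that $\tau(\lambda)^{-1}\tau(p\lambda)$ extends over $U_1$ and is the identity modulo $u$. Both extensions therefore preserve $X_1$. Consequently
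$$\epsilon=\epsilon_0(\lambda)\,\tau(p\lambda)=\epsilon_1(\lambda)\,\tau(\lambda)^{-1}\tau(p\lambda)$$
is defined over all of $Q$. The point $\epsilon\,\sigma(x)$ reduces to $\sigma(g)$ over $U_{01}$, hence over $Q$ because $u$ is a non-zero-divisor. ∎

**Proposition 3.3.** *Let $S$ be affine, and let $\gamma:S\to X_S$ be a morphism in the unstable motivic homotopy category over $S$. There are $r\ge0$ and a morphism of schemes $g:S\times Q^r\to X_r$ such that $\gamma^*\theta=\operatorname{tr}^r(g^*\theta_r)$.*

*Proof.* Using $\sigma$ for the transition maps, define
$$\mathcal E=\operatorname{colim}_r\operatorname{Hom}(-\times Q^r,X_r),\qquad \mathcal F=\mathcal E(-\times\Delta^\bullet).$$
On rings, $\mathcal E$ commutes with filtered colimits and takes Milnor squares to pullbacks, because each $X_r$ is open in an affine space. The simplicial presheaf $\mathcal F$ is $\mathbb A^1$-invariant.

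**Step 1.** The map $\mathcal F(R)\to\mathcal F(R/J)$ is a Kan fibration. In suitable coordinates, a lifting problem for an $n$-dimensional horn is a point of $\mathcal E$ over
$$R[t_1,\dots,t_n]/(Jt_1\cdots t_n),$$
which we must lift to $R[t_1,\dots,t_n]$. The substitution $t\mapsto\lambda t$ connects this point to one defined over $R$, and the latter lifts. So Lemma 3.2 applies. It follows that $\mathcal F$ takes Milnor squares to homotopy pullbacks.

**Step 2.** Let $R\to R'$ be étale with $R/f=R'/f$. Choose a tuple $b_0$ of generators of the $R$-algebra $R'$. Inductively write $b_N=c_N+fb_{N+1}$ with $c_N$ a tuple in $R$. Put
$$R_\infty=\operatorname{colim}\big(R[y_0]\to R[y_1]\to\cdots\big),\qquad y_N\mapsto c_N+fy_{N+1}.$$
Then $y_N\mapsto b_N$ defines a surjection $R_\infty\to R'$ of flat $R$-algebras which is bijective modulo $f$. Its kernel is flat and vanishes modulo $f$, so $f$ acts bijectively on it. Therefore $R_\infty,\ R_\infty[1/f],\ R',\ R'[1/f]$ form a Milnor square.

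By finitariness and $\mathbb A^1$-invariance, $\mathcal F(R)\simeq\mathcal F(R_\infty)$ and $\mathcal F(R[1/f])\simeq\mathcal F(R_\infty[1/f])$. So $\mathcal F$ satisfies affine Nisnevich excision. For an $\mathbb A^1$-invariant presheaf with this property, motivic localisation does not change $\pi_0$ on affines [AHW, Theorem 5.1.3]. Hence the composite of $\gamma$ with $X\to\mathcal F$ is represented by some $g\in\mathcal E(S)$.

**Step 3.** The rule $g\mapsto\operatorname{tr}^r(g^*\theta_r)$ defines maps of presheaves
$$\operatorname{Hom}(-\times Q^r,X_r)\longrightarrow\Omega^\infty\Sigma^{2m-1,m}\mathrm{MGL}.$$
By (3.1) they are compatible up to homotopy as $r$ varies. They thus define a map on the sequential colimit $\mathcal E$, and so on $\mathcal F$, which extends $\theta$. Applying this map to the conclusion of Step 2 finishes the proof. ∎

### 3.2 Proof of Theorem 3.1

By compactness, $\alpha$ is the pullback of a Thom class along an unstable pointed map $S^{2n,n}\to\mathrm{Th}(F)$ over $S$. Here $F$ is a vector bundle on a Grassmannian over $\mathbb Z$, and we may add trivial bundles to $F$ by increasing $n$.

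Take an affine Jouanolou torsor over the Grassmannian. Let $Z$ be the total space of a vector bundle on this torsor, chosen so that $T_Z\oplus F$ is trivial. For a closed embedding $Z\subset\mathbb A^M$, the normal bundle is stably isomorphic to $F$. So, after increasing $M$ and $n$, we have $\mathrm{Th}(F)\simeq\mathbb A^M/(\mathbb A^M\smallsetminus Z)$ compatibly with Thom classes.

Let $X=\mathbb A^{M+1}\smallsetminus(Z\times0)$, pointed by $(0,1)$. Collapsing the contractible subspace $(\mathbb A^M\smallsetminus Z)\times\mathbb A^1\cup\mathbb A^M\times1$ gives $X\simeq\mathrm{Th}(F)\wedge\mathbb G_m$. Under this equivalence $\theta$ is, up to sign, the product of the Thom class with the class $\{t\}$ of the coordinate on $\mathbb G_m$. We obtain an unstable map $S\times Q^n\times\mathbb G_m\to X$ which pulls $\theta$ back to $\pm\alpha\,[L_1]^{\times n}\{t\}$.

Apply Proposition 3.3, then rename $X_r$ as $X=\mathbb A^M\smallsetminus Z$ and increase $n$. With $S'=S\times Q^n$, we get a morphism of schemes $g:S'\times\mathbb G_m\to X$ such that
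$$g^*\theta=a+b\{t\},\qquad \operatorname{tr}^n b=\pm\alpha.$$
It remains to represent $\pm b[L_1]$ by a closed subscheme of $S'\times Q$.

On $S'\times U_{01}$ consider the map to $\mathbb A^M$ given by
$$\tilde g=x_0+p_N(s)\,(g(u)-x_0),$$
and let $V$ be the derived preimage of $Z$. For $N$ large, $V$ is closed in $S'\times Q$. Indeed, $\tilde g$ extends over $U_0$ and equals $x_0$ on $L_0$. Next choose $f\in I_Z\otimes\mathcal O(S')[u^{\pm1}]$ with $f(g)=1$. Then $f(\tilde g)$ vanishes on $V$, extends over $U_1$, and equals $1$ on $L_1$.

The subscheme $V$ misses the pair of lines $Y=\{v=0\}$. By purity and homotopy invariance, restriction identifies the cohomology of $(Q,Y)$ with that of
$$(U_{01},Y\cap U_{01})=\mathbb G_m\times(\mathbb A^1,\{0,1\}).$$
On the latter pair, the class of $V$ is the suspension of $g^*\theta$, by the definition of $\theta$. The resulting map from the cohomology of $\mathbb G_m$ to that of $Q\simeq S^1\wedge\mathbb G_m$ kills constants and sends $\{t\}$ to $\pm[L_1]$. Hence $[V]=\pm b[L_1]$, and $\operatorname{tr}^{n+1}[V]=\pm\alpha$. ∎

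## 4. A moving lemma for quasi-smooth cycles

Fix a finite type morphism $S\to B$ of affine schemes whose fibres have dimension $\le e$.

**Theorem 4.1.** *If $j\ge e$, every geometric class in $\Omega^j(S)$ is a $\Lambda$-linear combination of classes of cycles which are quasi-finite over $B$.*

For a cycle $V$, let $d(V)$ be the largest dimension of a fibre of $V\to B$. Let $G(c,d)$ be the $\Lambda$-span of the classes of cycles of codimension $\ge c$ with $d(V)\le\max(d,0)$.

**Lemma 4.2.** *Let $V$ be a cycle of codimension $c$ with $d(V)\le d$. Let $\gamma$ be a polynomial over $\Lambda$ in Chern classes of vector bundles on $V$, all of whose monomials have degree $\ge r$. Then $\int_V\gamma\in G(c+r,d-r)$.*

*Proof.* If a bundle $F$ of rank $a+1>1$ occurs, then (2.1) gives
$$\int_V\gamma=\int_{\mathbb P(F)}c_1(\mathcal O(1))^a\,\gamma\,(1+\epsilon)^{-1}.$$
This replaces $(c,d,r)$ by $(c-a,d+a,r+a)$, and $F$ becomes an extension of bundles of smaller rank. So we may assume that only line bundles occur.

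We argue by induction on $r$. For $r=0$, represent each first Chern class by the derived zero locus of the zero section. This leaves the underlying space unchanged.

Let $r\ge1$, and let $H$ be a very ample line bundle on $V$. By [GLL, Theorem 5.1], for all large $n$ there is a section of $H^n$ on the classical truncation whose zero locus contains no positive-dimensional component of any fibre over $B$. For large $n$ this section lifts to $V$, by Serre vanishing for the homotopy sheaves of $\mathcal O_V$. Its derived zero locus $V'$ has codimension $c+1$ and $d(V')\le\max(d-1,0)$.

Such bundles $H^n$ generate the Picard group of $V$. By the formal group law, $\gamma$ is therefore a sum of terms $c_1(H^n)\gamma'$ in which the monomials of $\gamma'$ have degree $\ge r-1$. The inductive hypothesis applies to each $\int_{V'}\gamma'$. ∎

*Proof of Theorem 4.1.* Let $V$ have codimension $c\ge e$ and $d=d(V)\ge1$. It suffices to show that $[V]\in G(c,d-1)$.

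Embed $V$ in $\mathbb P^N_S$ with $N\ge1$. The virtual codimension is $n=N+c$. The derived blow-up $W$ is projective and quasi-smooth over $\mathbb P^N_S$, of virtual relative dimension zero [KR, Theorem 4.1.5]. It is an isomorphism away from $V$. The preimage of $V$ is the support of a virtual Cartier divisor $E$, which is a $\mathbb P^{n-1}$-bundle over $V$ with $\mathcal O(-E)|_E=\mathcal O(1)$. Thus $W$ is a cycle of codimension $-N$, and
$$d(W)\le\max(N+e,\ d+n-1)=d+n-1.$$
By (2.1),
$$\int_W c_1(\mathcal O(E))\,c_1(\mathcal O(-E))^{n-1}=[V]+\int_V\epsilon .$$
Lemma 4.2 shows that both integrals belong to $G(c,d-1)$. ∎

## 5. Integration along the quadric

In this section all schemes are over $\mathbb Z[1/\ell]$. We show how to apply $\operatorname{tr}$ to mod-$\ell$ classes without losing geometricity.

### 5.1 Integration against a torsion class

**Proposition 5.1.** *Let $S$ be affine and $\bar U\to S$ smooth and projective. Let $D=D_1+D_2$ be a sum of effective Cartier divisors whose complement $U$ is affine. Let $\Psi_i\in\mathrm{Pic}(\bar U,D_i)$, and assume that $\Psi_2^\ell$ is trivial. If $j\ge0$ and $\alpha\in\Omega^j(U)$ is geometric, then so is*
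$$\int_U\alpha\,c_1(\Psi_1)\,c_1(\Psi_2).$$

*Proof.* By Theorem 4.1, applied to the identity of $U$, we may assume that $\alpha=[V]$ with $V\to U$ finite. In particular $V$ is affine.

**Step 1.** We construct a projective quasi-smooth $\bar V\to\bar U$ such that $V$ is open and closed in $\bar V|_U$.

Embed $V$ in $\mathbb A^N_U$. Its conormal bundle is the image of an idempotent matrix, so it is classified by a map from $V$ to a scheme $J$ of idempotent matrices. The scheme $J$ is smooth and affine, and is the complement of a divisor in a product $\bar J$ of two Grassmannians. The conormal bundle of $V$ in $T=\mathbb A^N_U\times J$ is the sum of the previous one and of $\Omega^1_J$. It is therefore the restriction of a vector bundle $F$ on $\bar J$.

Since $T$ is affine, this identification lifts to a map $F|_T\to\operatorname{fib}(\mathcal O_T\to\mathcal O_V)$. We obtain a section of $F^\vee$ on $T$, and a closed immersion of $V$ into its derived zero locus. This immersion has vanishing cotangent complex, so it is also open.

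Now $T$ is the complement of a Cartier divisor in $\mathbb P^N_{\bar U}\times\bar J$. After twisting by a multiple of that divisor, the section extends. Let $\bar V$ be its derived zero locus. Then $V$ is open in $\bar V|_U$, and it is closed because it is proper over $U$.

**Step 2.** Let $y$ be the canonical section of $\mathcal O(D)$, and let $\varepsilon$ be the idempotent on $\bar V|_U$ which equals $1$ exactly on $V$. For large $n$, the section $y^n\varepsilon$ extends to a section $w$ of $\mathcal O(nD)$ on $\bar V$. Increasing $n$, we may assume that $w(w-y^n)$ is nullhomotopic. This gives a $\bar U$-morphism to a classical double cover,
$$q:\bar V\longrightarrow\mathcal D=\{w(w-y^n)=0\}\subset\operatorname{Tot}\mathcal O(nD),$$
with $q^{-1}\{w\ne0\}=V$.

The scheme $\mathcal D$ consists of two copies of $\bar U$ glued along $nD$. Collapsing the copy $w=0$ gives a map of cdh sheaves $\mathcal D\to\bar U/D$. For a relative class $\kappa$ on $(\bar U,D)$, write $\kappa_{\mathcal D}$ for its pullback. Then $q^*\kappa_{\mathcal D}$ is the extension by zero of $\kappa|_V$. The Gysin map of $\bar V$ restricts over $U$ to that of $V$ on the summand $V$, so
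$$\int_U[V]\,\kappa=\int_{\bar V}q^*\kappa_{\mathcal D}.\tag{5.1}$$

**Step 3.** The class $\Psi_2-1\in KH_0(\bar U,D_2)$ is nilpotent, and $\Psi_2^\ell=1$. Hence $\Psi_2-1$ is killed by a power of $\ell$, and so is
$$\xi=(\Psi_1-1)(\Psi_2-1)\in KH_0(\bar U,D).$$
The map $K\to KH$ is an equivalence modulo $\ell$ [We], so its cofibre has uniquely $\ell$-divisible homotopy groups. Thus $\xi_{\mathcal D}$ lifts to $K_0(\mathcal D)$, that is, to a difference of vector bundles.

The cobordism Chern class $c_2$ is a map from $\Omega^\infty K$ to a cdh sheaf of spaces. Since $L_{\rm cdh}K=KH$ [EM, §3.4], it factors through $\Omega^\infty KH$. The Whitney formula on $B\mathbb G_m\wedge B\mathbb G_m$ gives
$$c_2(\xi)=c_1(\Psi_1)\,c_1(\Psi_2)\,\upsilon,$$
where $\upsilon\in\Omega^0(\bar U)$ is a polynomial over $\Lambda$ in the two first Chern classes, with constant term $-1$. By (5.1), the integral in the statement equals $\int_{\bar V}q^*c_2(\xi_{\mathcal D})\,\upsilon^{-1}$. The integrand is a polynomial in Chern classes of vector bundles on $\bar V$, so the integral is geometric by Lemma 4.2. ∎

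### 5.2 A Moore surface

Let $\Gamma\subset\mathbb P^2$ be the curve $z^\ell=x^{\ell-1}y$, and let $\Pi=\mathbb P^2\smallsetminus\Gamma$, pointed by $(0:0:1)$. Tildes denote reduced homology and cohomology. Put $L=\mathcal O(1)|_\Pi$. We trivialise $L^\ell$ so that $z^\ell-x^{\ell-1}y=1$.

The normalisation $\mathbb P^1\to\Gamma$ is a universal homeomorphism inducing isomorphisms on residue fields, so it is an equivalence for cdh sheaves. It pulls $\mathcal O(1)$ back to $\mathcal O(\ell)$. Let $c\in\Omega^1(\Gamma)$ correspond to $c_1(\mathcal O_{\mathbb P^1}(1))$.

**Lemma 5.2.** *Let $S$ be a scheme.*

1. *There is an equivalence $\tilde h(\Pi_S)\simeq\Sigma^{1,1}\mathrm{MGL}/\ell$, whose bottom cell is given by $\partial c\in\mathrm{MGL}^{3,1}(\mathbb P^2_S,\Gamma_S)$. In particular $\tilde\Omega^{j+1}(\Pi_S)\cong\mathrm{MGL}^{2j,j}(S;\mathbb Z/\ell)$.*
2. *An $\mathrm{MGL}$-linear endomorphism of $\tilde h(\Pi_S)$ is invertible if, over each residue field $k$, it is non-zero on the bottom cell or non-zero on $\tilde\Omega^1(\Pi_k)$.*

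*Proof.* Restriction to $\Gamma$ sends the basis $1,\ c_1(\mathcal O(1)),\ c_1(\mathcal O(1))^2$ of the cohomology of $\mathbb P^2$ to $1,\ \ell c,\ 0$. Part (1) follows from (2.2), the last basis element accounting for the base point.

Pullback to residue fields is conservative [BH, Proposition B.3], so for (2) we work over a field. Consider the cofibre sequence
$$\mathrm{MGL}\xrightarrow{\iota}\mathrm{MGL}/\ell\xrightarrow{\beta}\Sigma\mathrm{MGL}.$$
Since $\mathrm{MGL}^{0,0}(k)=\mathbb Z$ and $\mathrm{MGL}^{1,0}(k)=0$, every endomorphism of $\mathrm{MGL}/\ell$ has the form $n+b\beta$ with $n\in\mathbb Z$. The element $\beta b\in\mathbb Z$ is torsion, hence zero. So the endomorphism multiplies both $\iota$ and $\beta$ by $n$, and $(b\beta)^2=0$. Either hypothesis implies $\ell\nmid n$, which gives invertibility. ∎

### 5.3 A torsion correspondence

Let $\bar C\to\Pi$ be the $\mathbb P^1$-bundle with tautological line bundle $M$ and homogeneous coordinates $z_0\in M$ and $z_1\in M\otimes L^{-1}$. Let $C$ be the complement of the divisor $z_0^\ell=z_1^\ell$. It is affine, and on it we trivialise $M^\ell$ so that $z_1^\ell-z_0^\ell=1$.

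The sections $P_i=\{z_i=0\}$ lie in $C$, with $M|_{P_0}\cong L$ and $M|_{P_1}\cong\mathcal O$. The function $z_0^\ell/z_1^\ell$ equals $1$ on the boundary. Hence
$$\Psi=\mathcal O(P_0-P_1)$$
is an $\ell$-torsion element of the relative Picard group.

The sections $f=zz_1-z_0$ and $g=xz_1$ generate $M$ on $C$. This is clear where $z_1=0$. Where $x=0$ we have $z^\ell=1$, so $f=0$ would force $z_0^\ell=z_1^\ell$. Consider the finite syntomic double cover
$$\pi:C'=\{a^2-f^\ell a+g^\ell=0\}\subset\mathbb A^1_C\longrightarrow C,$$
and let $D'=\{a=g=0\}$. Near $D'$ we have $a=g^\ell/(f^\ell-a)$. Thus $D'$ is a Cartier divisor, it maps isomorphically onto $\{g=0\}$, and $\operatorname{div}(a)=\ell D'$.

Let $x'$ be the canonical section of $\mathcal O(D')$, and trivialise $\mathcal O(\ell D')$ so that $x'^\ell=a$. Near $D'$, the section $x'f/g$ has $\ell$-th power $f^\ell/(f^\ell-a)\equiv1 \pmod a$. Extend its restriction to $\ell D'$ to a global section $z'$ of $\mathcal O(D')$. Then $z'^\ell-1=x'^{\ell-1}y'$ for some section $y'$. We obtain a morphism
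$$\rho=(x':y':z'):C'\longrightarrow\Pi,\qquad \rho^*L=\mathcal O(D').$$

For a class $\alpha$ on $\Pi_S$, define $\delta(\alpha)$ to be the reduced part of
$$\int_{C/\Pi}(\pi_*\rho^*\alpha)\,c_1(\Psi).$$

**Theorem 5.3.** *Let $S$ be affine and $j\ge0$. Then $\delta$ is an automorphism of $\tilde\Omega^j(\Pi_S)$. For each $\alpha$ in this group, $\delta^n\alpha$ is geometric for some $n$.*

*Proof.* Each operation defining $\delta$ is induced by an $\mathrm{MGL}$-linear map compatible with base change. Since $\tilde h(\Pi_S)$ is dualisable, $\delta$ comes from an endomorphism of it. We have
$$\pi_*\rho^*c_1(L)=\pi_*[D']=c_1(M).$$
Over a field $k$, the image of $\delta c_1(L)$ in $\mathrm{CH}^1(\Pi_k)=\mathbb Z/\ell$ is therefore
$$c_1(M|_{P_0})-c_1(M|_{P_1})=c_1(L)\ne0.$$
So $\delta$ is invertible by Lemma 5.2(2).

Let $S'$ be affine, and let $\beta$ be a geometric class of non-negative degree on $\Pi_{S'}\times Q$. Then $\pi_*\rho^*\beta$ is geometric on $C_{S'}\times Q$, and $\delta\operatorname{tr}\beta$ is the reduced part of
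$$\int_{(C\times Q)/\Pi}(\pi_*\rho^*\beta)\,c_1(\Phi)\,c_1(\Psi).$$
This is geometric by Proposition 5.1. Taking the reduced part subtracts a pullback, so it preserves geometricity.

By Theorem 3.1 we may write $\alpha=\pm\operatorname{tr}^n[V]$. Since $\delta$ commutes with $\operatorname{tr}$, the class $\delta^n\alpha=\pm(\delta\operatorname{tr})^n[V]$ is geometric. ∎

## 6. Proof of rigidity

### 6.1 The diagonal

**Proposition 6.1.** *Let $B$ be a henselian local ring in which $\ell$ is invertible. Then $\mathrm{MGL}^{2j,j}(B;\mathbb Z/\ell)=0$ for $j\ge1$.*

*Proof.* By finitariness we may assume that $B$ is Noetherian. Let $k$ be its residue field. By Lemma 5.2 and Theorem 5.3, it suffices to show that every geometric class $\alpha\in\tilde\Omega^{j+1}(\Pi_B)$ is zero.

Apply Theorem 4.1 to $\Pi_B\to\operatorname{Spec}B$, with $e=2$. It shows that $\alpha$ vanishes on an open $U\subseteq\Pi_B$ whose complement is quasi-finite over $B$. Give $Y=\mathbb P^2_B\smallsetminus U$ a scheme structure containing $\Gamma_B$. Topologically, $Y_k$ is the disjoint union of $\Gamma_k$ and a finite set.

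The Kummer class of $\mathcal O(1)$ in $H^2_{\text{ét}}(Y,\mu_\ell)$ vanishes. Indeed, by proper base change we may check this on $Y_k$, and hence on the normalisation of $\Gamma_k$, where $\mathcal O(1)$ is an $\ell$-th power. So $\mathcal O_Y(1)$ has an $\ell$-th root.

Since $B$ is local and $\dim Y_k=1$, a suitable twist $N$ of this root is generated by two sections. We then have $N^\ell\cong\mathcal O_Y(1+r\ell)$ for some $r$, and $c_1(N)^2=0$. Therefore $\ell c_1(N)=c_1(N^\ell)$ extends to $\mathbb P^2_B$. It follows that
$$\partial c_1(N)\in\mathrm{MGL}^{3,1}(\mathbb P^2_B,Y)=[\Sigma^{1,1}1,h(U)]$$
is killed by $\ell$. By Lemma 5.2(1) it extends to an $\mathrm{MGL}$-linear map $\tilde h(\Pi_B)\to h(U)$.

The pullback of $N$ to $\mathbb P^1_B$ is $\mathcal O(1+r\ell)$. So the composite
$$\tilde h(\Pi_B)\longrightarrow h(U)\longrightarrow\tilde h(\Pi_B)$$
multiplies the bottom cell by $1+r\ell$, and is invertible by Lemma 5.2(2). Since $\alpha$ vanishes on $h(U)$, it is zero. ∎

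### 6.2 Lower degrees

The next lemma is the classical curve argument of [Su, GT, Ga], in the form suited to oriented theories [PY, HY].

**Lemma 6.2.** *Let $B$ be as in Proposition 6.1, with residue field $k$. Let $U\to\mathbb A^1_B$ be affine and étale, with $U_k=\mathbb A^1_k$. Any two sections $s_0,s_1$ of $U$ over $B$ induce the same map on $\mathrm{MGL}^{*,*}(-;\mathbb Z/\ell)$.*

*Proof.* We may assume that $B$ is Noetherian. Choose a compactification $\iota:U\to\bar U$ which is finite over $\mathbb P^1_B$, with boundary $Y$. Kummer theory and proper base change give an injection
$$\mathrm{Pic}(\bar U,Y)/\ell^r\hookrightarrow H^2_{\text{ét}}(\bar U,\iota_!\mu_{\ell^r})=H^2_c(\mathbb A^1_k,\mu_{\ell^r})=\mathbb Z/\ell^r .$$
Both sections map to $1$. So $\mathcal O(s_1)=\mathcal O(s_0)\otimes N^{\ell^r}$ for some $N\in\mathrm{Pic}(\bar U,Y)$.

The class $\nu=c_1(N)$ is nilpotent, of order bounded in terms of $\dim\bar U$. The formal group law gives $c_1(N^{\ell^r})\in\nu\cdot(\ell,\nu)^r$. For $r$ large, $c_1(\mathcal O(s_1))-c_1(\mathcal O(s_0))$ is therefore divisible by $\ell^2$ in $\Omega^1(\bar U,Y)=[1,h(U)]$. These two classes are the maps induced by the sections, and $\ell^2$ kills mod-$\ell$ cohomology. ∎

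*Proof of Theorem 1.1(1).* Put $E=\Sigma^{2j,j}\mathrm{MGL}/\ell$. Let $B$ be a henselian local ring in which $\ell$ is invertible, and let $I$ be a henselian non-unital $B$-algebra. By Milnor excision, $E(I):=E(B\oplus I,I)$ computes $E(A,I)$ for any $B$-algebra $A$ containing $I$ as an ideal. We must show that $\pi_nE(I)=0$ for $n\ge0$. We argue by induction on $n$, for all $(B,I)$ at once.

The ring $B\oplus I$ is henselian local, and $E(I)$ is a summand of $E(B\oplus I)$. So the case $n=0$ is Proposition 6.1.

For the inductive step, replace $B$ by $B\oplus I$, so that $I$ is an ideal of $B$ with split quotient. We use a henselian version of the Karoubi–Villamayor path ring. Let $(R,P)$ be the henselisation of the pair $(B[t],tI[t])$. Evaluation at $t=0$ and at $t=1$ extends to maps $e_0,e_1:R\to B$. The map $e_1:P\to I$ is surjective. Its kernel is an ideal contained in $P$, hence is henselian. By induction,
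$$e_1:\pi_{n+1}E(P)\longrightarrow\pi_{n+1}E(I)$$
is surjective.

By Lemma 6.2 and finitariness, $e_0$ and $e_1$ agree on $\pi_*E(R)$. Moreover $e_0(P)=0$, and $\pi_*E(I)\to\pi_*E(B)$ is injective. So the displayed surjection is zero. ∎

### 6.3 The sphere

**Lemma 6.3.** *Let $E$ be a $q$-connective motivic spectrum over a prime field in which $\ell\ne0$. If $X$ is a qcqs scheme of valuative dimension $\le d$ over that field, then $(E/\ell)(X)$ is $(q-d)$-connective.*

*Proof.* The cdh topos of $X$ has homotopy dimension $\le d$, and its points are henselian valuation rings [EHIK1]. So it suffices to prove $q$-connectivity on such a ring. In positive characteristic we may pass to its perfection, which does not affect $E/\ell$ [EK]. By the local uniformisation theorems of Zariski and Temkin [Te], the ring is then a filtered colimit of henselisations of smooth local algebras. On these the assertion is Morel's connectivity theorem. ∎

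*Proof of Theorem 1.1(2).* By finitariness we may assume that $A$ is Noetherian of finite dimension. Over a field in which $-1$ is a sum of squares, the Hopf map $\eta$ vanishes after inverting $2$. So it suffices to prove that $\pi_sE(A,I)=0$ for $s\ge0$, where $E=\Sigma^{2j,j}1/(\eta,\ell)$.

Let $F$ be the fibre of $1\to\mathrm{MGL}$. The cofibre of $E\otimes F^{\otimes n+1}\to E\otimes F^{\otimes n}$ is a sum of spectra $\Sigma^{-n}\Sigma^{2q,q}\mathrm{MGL}/\ell$ with $q\ge j$. By part (1), every class in $\pi_sE(A,I)$ lifts to $E\otimes F^{\otimes n}$ for all $n$.

The Schubert cells build $\mathrm{MGL}$ from $1/\eta$ using cells $\Sigma^{2a,a}1$ with $a\ge2$. Hence $\eta^2$ lifts to a map $\mathbb G_m^{\wedge2}\to F^{\otimes2}$ whose cofibre $G$ is $1$-connective. Since $\eta^2$ acts as zero on $E$, the map $E\otimes F^{\otimes2}\to E$ factors through $E\otimes G$. Iterating, $E\otimes F^{\otimes2n}\to E$ factors through $E\otimes G^{\otimes n}$. By Lemma 6.3, the group $\pi_s(E\otimes G^{\otimes n})(A,I)$ vanishes for large $n$. ∎

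## 7. Local vanishing of motivic cohomology

For $\ell$ invertible, $\mathbb Z(j)^{\rm mot}/\ell$ is represented by the pullback of Voevodsky's spectrum $H\mathbb Z/\ell$ from the base field; see [EM, Theorem 1.4 and Remark 3.7] and [BEM]. In particular it satisfies Milnor excision and carries the Milnor operations.

### 7.1 The vanishing range

*Proof of Theorem 1.3.* For the henselian statement, let $(R,J)=(A,\mathfrak m)$ and $n=d-j-1$. For the general statement, write $A=R/J$, where $R$ is an ind-smooth local algebra over the prime field and $J$ is henselian, and let $n=d-j$. In both cases put $\mathcal R(E)=(E/\ell)(R,J)$.

Let $q\ge1$. By Theorem 1.1, $\mathcal R(\Sigma^{2q,q}\mathrm{MGL})$ has homotopy only in negative degrees. If moreover $q>j+n$, then $\Sigma^{2q,q}\mathrm{MGL}/\ell$ is connective on $R$ and $1$-connective on $R/J$. This follows from Lemma 6.3 and from the vanishing above the diagonal on smooth schemes. In that case $\mathcal R(\Sigma^{2q,q}\mathrm{MGL})$ is also connective, hence zero.

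The same conclusions hold for the Brown–Peterson spectrum $\mathrm{BP}$, which is a retract of $\mathrm{MGL}_{(\ell)}$ [Ve]. The Hopkins–Morel–Hoyois theorem [Ho] gives
$$H\mathbb Z_{(\ell)}\simeq\mathrm{BP}/(v_1,v_2,\dots),$$
where $v_a$ has weight $\ell^a-1$. So $\Sigma^{2j,j}H\mathbb Z_{(\ell)}$ is a filtered colimit of finite extensions of the spectra
$$\Sigma^{|T|}\Sigma^{2q,q}\mathrm{BP},\qquad q=j+\sum_{a\in T}(\ell^a-1),$$
where $T$ runs over the finite sets of positive integers.

Such a term is killed by $\mathcal R$ unless $q\le j+n$, and this inequality forces $|T|\le\lambda_\ell(n)$. The surviving terms have homotopy in degrees $<|T|$. Therefore
$$H^i_{\rm mot}(R,J;\mathbb Z/\ell(j))=0\qquad\text{for } i\le2j-\lambda_\ell(n).$$

Fields and ind-smooth local rings have no motivic cohomology in degrees above the weight. So $H^i_{\rm mot}(A,\mathbb Z/\ell(j))$ vanishes for $j<i\le2j-\lambda_\ell(n)$ in the henselian case, and for $j<i<2j-\lambda_\ell(n)$ in general. By the Bockstein sequence, the integral groups in the asserted ranges have no $\ell$-torsion when $i\ge j+2$. They are torsion groups by [EM, Corollary 7.3 and Remark 7.4], and they vanish for $i=j+1$ by [EM, Corollary 7.8]. ∎

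*Proof of Corollary 1.4.* It suffices to treat the Nisnevich stalks $A$ of $X$. Since $d-j-1\le0$, Theorem 1.3 gives vanishing in degrees $j<i\le2j+1$ at every invertible prime. Soulé–Weibel vanishing [EM, Theorem 8.1] gives it for $i>j+d$, and $j+d\le2j+1$. So $\mathbb Z(j)^{\rm mot}(A)$ is supported in degrees $\le j$, after inverting the characteristic if it is positive. It then agrees with $\mathbb Z(j)^{\rm lse}(A)$ by [EM, Theorem 7.7]. ∎

### 7.2 The counterexamples

*Proof of Theorem 1.2.* Write $H^{*,*}$ for motivic cohomology with coefficients in $\mathbb Z/\ell$. Let
$$W_N=\Big\{\sum_{a=1}^Nx_ay_a=1\Big\}\Big/\mu_\ell,$$
where $\mu_\ell$ acts with weight $1$ on the $x_a$ and weight $-1$ on the $y_a$. This is a smooth affine $k$-variety of dimension $2N-1$.

We recall from [Vo] that $H^{*,*}(W_N)$ is free over $H^{*,*}(k)$ on the classes $v^a$ and $uv^a$ for $0\le a<N$. Here $u$ has bidegree $(1,1)$ and $v$ has bidegree $(2,1)$, and the Künneth formula holds. Since $k$ is algebraically closed, the Milnor operations $Q_a$ are derivations. They satisfy $Q_au=v^{\ell^a}$ and $Q_av=0$, and $Q_0$ is the Bockstein.

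Fix $1\le m\le j-1$ and put $q=j+w_m$. Let
$$W=W_{j-m+1}\times\prod_{b=1}^mW_{\ell^b+1},\qquad \vartheta=v_0^{\,j-m-1}u_0u_1\cdots u_m\in H^{2j-m-1,\,j}(W).$$
Then $\dim W=2q+m+1$, and
$$\gamma:=Q_m\cdots Q_0\vartheta=\pm v_0^{\,j-m-1}\det\big(v_b^{\ell^a}\big)_{0\le a,b\le m}\in\mathrm{CH}^q(W)/\ell .$$
This class is non-zero, because the basis element $v_0^{j-m}\prod_{b\ge1} v_b^{\ell^b}$ occurs with coefficient $\pm1$.

(1) Let $R$ be the localisation of $\mathcal O(W)[s]$ at the elements congruent to $1$ modulo $s(1-s)$, and let $J=s(1-s)R$. Then $A=k\oplus J$ is a local ring. By Milnor excision, $H^{*,*}(R,J)$ is a summand of $H^{*,*}(A)$.

We have $\operatorname{Spec}R/J=W\sqcup W$. Consider the boundary $\partial(\vartheta,0)\in H^{2j-m,j}(R,J)$. The operation $Q_m\cdots Q_0$ sends it to $\pm\partial(\gamma,0)$. This is non-zero: the map $\mathrm{CH}^q(W)\to\mathrm{CH}^q(R)$ is surjective, so every class in $\mathrm{CH}^q(R)/\ell$ has equal restrictions to the two copies of $W$.

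Thus $\partial(\vartheta,0)$ has non-zero Bockstein. Its integral Bockstein is an element of order $\ell$ in $H^{2j-m+1}_{\rm mot}(A,\mathbb Z(j))$.

(2) Let $N\subset\mathbb A^2$ be the nodal cubic obtained from $\mathbb A^1$ by identifying $0$ and $1$. By cdh descent,
$$H^{*,*}(W\times N)=H^{*,*}(W)\oplus H^{*-1,*}(W).$$
Let $\vartheta'$ and $\gamma'$ be the copies of $\vartheta$ and $\gamma$ in the second summand. Let $(R,J)$ be the henselisation of $W\times\mathbb A^2$ along $W\times N$. Then $A=k\oplus J$ is a henselian local ring.

Since $R$ is ind-smooth, $H^{2q+1,q}(R)=0$. Hence $\partial\gamma'\ne0$ in $H^{*,*}(R,J)$. As before, $\partial\vartheta'$ has non-zero Bockstein, and we obtain an element of order $\ell$ in $H^{2j-m+2}_{\rm mot}(A,\mathbb Z(j))$.

As $m$ varies, these degrees cover the asserted ranges. Finally, $A$ is the filtered colimit of the local rings of its finitely generated $k$-subalgebras in case (1), and of their henselisations in case (2). Motivic cohomology is finitary, so an element of order $\ell$ already exists on one of these rings. ∎

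**Remark 7.1** (Sharpness). The rings just obtained have dimension at most $d=\dim W+1$ in case (1), and at most $d=\dim W+2$ in case (2). In both cases the argument of $\lambda_\ell$ in Theorem 1.3 is $j+2w_m+m+2$. For fixed $j$ and $m$, this is smaller than $w_{m+1}$ once $\ell$ is large. Theorem 1.3 then gives $\ell$-local vanishing up to degree $2j-m$, respectively $2j+1-m$. The class constructed above lies in the next degree.
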